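\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Sharp interior decay of Steklov eigenfunctions on polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u_j$ be the harmonic extensions of the eigenfunctions of the Dirichlet to Neumann map, with eigenvalues $\sigma_j$, on a Lipschitz polyhedron $\Omega\subset\R^d$. We determine the size of the $u_j$ inside $\Omega$ in every dimension. We (i) prove that, unless $\Omega$ is a Coxeter polytope, the sum of $|u_j(x)|^2$ over a spectral window of bounded length around $\lambda$ is comparable to $\lambda^{-2\gamma}(\log\lambda)^\kappa$, where $\gamma$ and $\kappa$ are read off from the tangent cones of $\Omega$, (ii) prove that on Coxeter polytopes the decay is exponential, and (iii) deduce that Coxeter polytopes are the only polyhedra whose Steklov nodal sets can be dense at the wavelength scale. For a convex polytope, $\kappa=0$ and $\gamma=\pi/\alpha$, where $\alpha$ is the largest dihedral angle that is not a submultiple of $\pi$. We also show that, on an arbitrary Lipschitz domain, one piece of curved edge with such an angle rules out rapid decay.
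\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\Subset\R^d$, $d\geq2$, be open and connected with Lipschitz boundary. We write $\HH f$ for the harmonic extension of $f\in H^{1/2}(\pO)$ and $\Lambda f:=\partial_\nu\HH f$ for the Dirichlet-to-Neumann (DtN) map. Its eigenvalues $0=\sigma_0<\sigma_1\leq\dots$ form the Steklov spectrum. Let $\{\phi_j\}$ be a real orthonormal basis of $L^2(\pO)$ with $\Lambda\phi_j=\sigma_j\phi_j$, and put $u_j:=\HH\phi_j$, so that
$$
\Delta u_j=0\text{ in }\Omega,\qquad \partial_\nu u_j=\sigma_ju_j\text{ on }\pO .
$$
This paper is about the size of $u_j(x)$ at a fixed point $x\in\Omega$ as $j\to\infty$.

We call $\Omega$ a \emph{polyhedron} if $\pO$ lies in finitely many hyperplanes. Convexity is not assumed. Faces of dimension $d-1$ are called facets and faces of dimension $d-2$ are called edges. As in~\cite{GW}, the angles in $\EE:=\{\pi/n:n=1,2,\dots\}$ are called \emph{exceptional}. A \emph{Coxeter polytope} is a polyhedron all of whose dihedral angles are exceptional. These are the products of Weyl alcoves~\cite{Cox}. In $\R^3$, for example, they are the boxes, three families of triangular prisms and three shapes of tetrahedra.

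Near $p\in\pO$, a polyhedron coincides with $p+\cone_p$ for an open cone $\cone_p$. Let $k(p)$ be the least $k$ such that $\cone_p$ is isometric to the product of a cone in $\R^k$ with $\R^{d-k}$. Up to a constant factor, there is a unique positive harmonic function $h_p$ on $\cone_p$ vanishing on $\partial\cone_p$. It is homogeneous of some degree $\mu(p)>0$, and we set
$$
\gamma(p):=\mu(p)+\frac{k(p)-2}{2}.
$$
Inside an edge of angle $\alpha$ this gives $\gamma(p)=\pi/\alpha$. By a \emph{chamber} we mean a fundamental chamber of a finite reflection group, half-spaces included. Define
$$
\Sigma:=\{p\in\pO:\cone_p\text{ is not a chamber}\},\qquad \gamma:=\min_{p\in\Sigma}\gamma(p).
$$
The set $\Sigma$ is empty exactly when $\Omega$ is a Coxeter polytope. Otherwise, let $\kappa\in\{0,\dots,d-2\}$ be the largest integer for which there are $p_0,\dots,p_\kappa\in\Sigma$ such that $\gamma(p_i)=\gamma$ for all $i$, $k(p_0)>\dots>k(p_\kappa)$, and each $\cone_{p_{i+1}}$ is a tangent cone of $\cone_{p_i}$. Thus $\kappa=0$ unless two nested faces both attain the minimum.

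Our main theorem gives matching upper and lower bounds in every spectral window.

\begin{theorem}\label{t:main}
Let $\Omega\subset\R^d$ be a polyhedron which is not a Coxeter polytope, and let $x\in\Omega$. Then there are $L,c,C>0$ such that for all large $\lambda$,
\begin{equation}\label{e:main}
c\,\lambda^{-2\gamma}(\log\lambda)^\kappa\leq\sum_{|\sigma_j-\lambda|\leq L}|u_j(x)|^2\leq C\lambda^{-2\gamma}(\log\lambda)^\kappa .
\end{equation}
For fixed $L$, the upper bound is locally uniform in $x$. If $\Omega$ is convex, then $\kappa=0$ and $\gamma=\pi/\alpha_*$, where $\alpha_*$ is the largest dihedral angle of $\Omega$ not in $\EE$. If $\Omega$ is not convex, then $\frac12<\gamma<1$.
\end{theorem}

Since $\#\{j:\sigma_j\leq\lambda\}=O(\lambda^{d-1})$, it follows that for every $x\in\Omega$
\begin{equation}\label{e:individual}
|u_j(x)|=O\big(\sigma_j^{-\gamma}(\log\sigma_j)^{\kappa/2}\big),\qquad
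\limsup_{j\to\infty}\ \sigma_j^{\gamma+\frac{d-2}{2}}(\log\sigma_j)^{-\kappa/2}|u_j(x)|>0 .
\end{equation}

When $\pO$ is smooth, $u_j(x)=O(\sigma_j^{-\infty})$~\cite{HL}, and when it is analytic the decay is exponential~\cite{PST,GT}. Domains with corners have been understood only in the plane, starting with the work of Levitin, Parnovski, Polterovich and Sher~\cite{LPPS}. Galkowski, Malagutti and Wang~\cite{GMW} proved the upper bound $O(\sigma_j^{-\pi/\alpha_{\max}+\e})$ on curvilinear polygons with largest angle $\alpha_{\max}$. Galkowski and Wang~\cite{GW} proved that $\limsup_j\sigma_j^{\pi/\alpha}\|u_j\|_{L^2(B)}>0$, for every ball $B\subset\Omega$, on a family of planar domains with one corner of angle $\alpha\notin\EE$. Their proof uses a conformal map. For polyhedra in dimension $d\geq3$ there are results on eigenvalue asymptotics, see~\cite{GLPS} for cuboids and~\cite{Park} for the regular tetrahedron. Apart from cuboids, where variables separate, we know of no earlier sharp result on their eigenfunctions in the interior.

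The polyhedra left out of Theorem~\ref{t:main} behave like analytic domains.

\begin{theorem}\label{t:coxeter}
Let $\Omega$ be a Coxeter polytope. There are $c,C>0$ such that every Steklov eigenfunction $u$ with eigenvalue $\sigma$ and $\|u\|_{L^2(\pO)}=1$ satisfies
$$
|u(x)|\leq C(1+\sigma)^d\,e^{-c\sigma\dist(x,\pO)},\qquad x\in\Omega .
$$
Moreover, the basis $\{\phi_j\}$ can be chosen so that $u_j$ changes sign in $\Omega\cap B(x,C/\sigma_j)$ for all $j\geq1$ and all $x\in\overline\Omega$.
\end{theorem}

Girouard and Polterovich~\cite[Open Problem 10(i)]{GP} asked whether Steklov nodal sets are dense in $\Omega$ at the scale $1/\sigma$. Bruno and Galkowski~\cite{BG} showed that this fails on a dense family of analytic planar domains, and Decio~\cite{Dec} studied density near the boundary. The two theorems above answer the question for all polyhedra.

\begin{corollary}\label{c:nodal}
For a polyhedron $\Omega\subset\R^d$ the following are equivalent.
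\begin{enumerate}
\item $\Omega$ is a Coxeter polytope.
\item $u_j(x)=O(\sigma_j^{-\infty})$ for some $x\in\Omega$.
\item For some choice of $\{\phi_j\}$ and some $C$, the nodal set of $u_j$ is $C/\sigma_j$-dense in $\Omega$ for all $j\geq1$.
\end{enumerate}
If they fail, then for each $x\in\Omega$ there are $r,L>0$ such that, for any choice of $\{\phi_j\}$ and all large $\lambda$, some $u_j$ with $|\sigma_j-\lambda|\leq L$ has no zero in $B(x,r)$.
\end{corollary}

Our last theorem is a lower bound that needs neither flat faces nor any information about the rest of the boundary. Up to an $\e$ in the power, it extends~\cite[Theorem 1.1]{GW} to all dimensions and to all Lipschitz domains with an edge.

\begin{theorem}\label{t:curved}
Let $\Omega\Subset\R^d$ be any Lipschitz domain. Suppose that a smooth diffeomorphism of a neighborhood of $p\in\pO$ maps $\Omega$ locally to the product of a planar wedge with $\R^{d-2}$, and that the two faces of $\Omega$ meet at $p$ at an angle $\alpha\in(0,2\pi)\setminus\EE$. Then for all $x\in\Omega$ and $s>\frac\pi\alpha-\frac12$,
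$$
\sum_j\sigma_j^{2s}|u_j(x)|^2=\infty .
$$
In particular, $\limsup_j\sigma_j^{\frac\pi\alpha+\frac{d-2}2+\e}|u_j(x)|=\infty$ for every $\e>0$.
\end{theorem}

\begin{remark}
On the regular tetrahedron, $\gamma=\pi/\arccos(1/3)\approx2.55$. On a non-convex polyhedron the rate may be set by a vertex. At the tip of a thin dent in $\R^3$ shaped like a regular triangular pyramid, $\gamma(p)$ is close to $\frac12$, while along the edges of the dent it is close to $\frac35$.
\end{remark}

\begin{remark}
The two powers in~\eqref{e:individual} agree when $d=2$. For $d\geq3$ the gap between them reflects how the sum~\eqref{e:main} is shared among the eigenfunctions in a window, and we do not determine this for a general polyhedron. The upper bound in~\eqref{e:individual} is attained on prisms in every dimension (Lemma~\ref{l:prism}). The range of $s$ in Theorem~\ref{t:curved} cannot be extended below $\frac\pi\alpha-\frac12$, by Theorem~\ref{t:main}, but we prove no upper bound for curved faces.
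\end{remark}

\medskip
\noindent\textbf{Outline of the proof.}
We have $u_j(x)=\langle P_x,\phi_j\rangle$, where $P_x$ is the Poisson kernel, so~\eqref{e:main} describes the spectral measure of $P_x$. Near an edge of angle $\alpha$, $P_x$ behaves like the power $\frac\pi\alpha-1$ of the distance to the edge, and each application of $\Lambda$ lowers the power by one. We take this mechanism from~\cite{GW}. In Section~\ref{s:chains} we study $f_x=\Lambda^NP_x$ with $N=\lfloor\gamma\rfloor$. The main difficulty is to show that exceptional edges, and the vertices at which only such edges meet, produce no singularity in any power of $\Lambda$. This follows from an identity that underlies Gaudin's Bethe wave functions for root systems~\cite{Gau}.

The regularity of $f_x$ controls its spectral measure only on dyadic intervals. To pass to intervals of bounded length we use, in Section~\ref{s:windows}, dilations about a boundary point $p$. After a cutoff, dilation by $t$ intertwines $\Lambda$ with $t\Lambda$ up to a bounded operator, so it moves the window at $\lambda$ to the window at $t\lambda$. Since $f_x$ is stable under the generator of these dilations, averaging in $t$ bounds each window by a dyadic average. This is in the spirit of Mourre's method~\cite{Mou}. Since $f_x$ is asymptotically homogeneous at $p$, the same comparison bounds each window from below. Neither step requires a parametrix or any knowledge of scattering at the vertices.

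In Section~\ref{s:coxeter} we treat Coxeter polytopes, using the integrability of the Robin problem on a Weyl alcove~\cite{Gut,EOS}. The theorems are proved in Section~\ref{s:proofs}. The facts we need about the geometry of polyhedra are in Appendix~\ref{s:geometry}.

\section{Powers of the Dirichlet to Neumann map applied to the Poisson kernel}\label{s:chains}

In this section we estimate $\Lambda^NP_x$ near $\Sigma$. We first recall three facts that hold on any bounded Lipschitz domain.

\smallskip
\noindent(F1) \emph{The boundary Harnack principle}~\cite{JK}. Let $q\in\pO$ and let $r$ be small. Let $v$ and $h>0$ be harmonic in $\Omega\cap B(q,2r)$ and vanish on $\pO\cap B(q,2r)$. Let $z\in\Omega\cap B(q,r)$ satisfy $\dist(z,\pO)\geq cr$. Then, on $\Omega\cap B(q,r)$, the ratio $v/h$ is H\"older continuous up to the boundary, and
$$
h\leq Ch(z),\qquad \frac{|v|}{h}\leq\frac{C}{h(z)}\Big(r^{-d}\int_{\Omega\cap B(q,2r)}v^2\Big)^{1/2}.
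$$
The factor $2$ may be replaced by any number larger than $1$. On a Lipschitz cone this holds for all $r$. In particular, a harmonic function on $\cone_p$ that vanishes on $\partial\cone_p$ and is $o(|y|^{\mu(p)})$ at infinity is zero.

\smallskip
\noindent(F2) The form domain of $\Lambda$ is $H^{1/2}(\pO)$. Hence $\|(1+\Lambda)^sg\|_{L^2}\asymp\|g\|_{H^s}$ for $|s|\leq\frac12$, and $\#\{j:\sigma_j\leq\lambda\}=O(\lambda^{d-1})$.

\smallskip
\noindent(F3) We have $\|\HH g\|_{L^2(\Omega)}\leq C\|g\|_{L^2(\pO)}$~\cite{Dah}. If $\chi$ is Lipschitz, then $[\Lambda,\chi]$ is bounded on $L^2(\pO)$ with norm at most $C\|\chi\|_{C^{0,1}}$~\cite{KLS}, \cite[Theorem 1.1]{Shen}.

\smallskip
Throughout this section and the next, $\Omega$ is a polyhedron and, except in Lemma~\ref{l:chamber}, $\Sigma\neq\emptyset$. We call $B=B(p,r)$ a \emph{conical ball} if $p\in\pO$ and $\Omega\cap B=(p+\cone_p)\cap B$. We set
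$$
\rho:=\dist(\cdot,\Sigma),\qquad N:=\lfloor\gamma\rfloor,\qquad a:=\gamma-N,\qquad m(\e):=\e^{2a}\log^\kappa(2+\e^{-1}).
$$
By Lemma~\ref{l:basic}, $0<a<1$, and $N=0$ exactly when $\Omega$ is not convex.

\subsection{Boundary data that are singular along $\Sigma$}
For $g$ locally Lipschitz on $\pO\setminus\Sigma$, let
$$
[g]^2:=\sup_{\e>0}\frac{\e}{m(\e)}\int_{\pO\cap\{\e\leq\rho\leq2\e\}}\big(|g|^2+\rho^2|\nabla g|^2\big)\,dS ,
$$
where $\nabla$ is the tangential gradient. For $\omega\in\{1,2,4,\dots\}$ let $\Pi_\omega:=1_{[\omega,2\omega)}(1+\Lambda)$.

\begin{lemma}\label{l:dyadic}
Suppose that $[g]<\infty$. Then $g\in L^1\cap H^{-1/2}$ and
\begin{equation}\label{e:dyadic}
\|\Pi_\omega g\|_{L^2}^2\leq C[g]^2\,\omega\, m(1/\omega).
\end{equation}
If $g$ is supported in $\{\e/K\leq\rho\leq K\e\}$, then for $|s|<\frac12$,
\begin{equation}\label{e:layer}
\|g\|_{H^s}\leq C_{s,K}[g]\,\e^{-s}\big(m(\e)/\e\big)^{1/2}.
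\end{equation}
\end{lemma}

\begin{proof}
For $s\geq0$, \eqref{e:layer} follows by interpolation between $L^2$ and $H^1$. On each facet, the set $\{\rho\leq K\e\}$ lies in finitely many slabs of width $O(\e)$. The one-dimensional fractional Hardy inequality therefore gives $\|v\|_{L^2(\rho\leq K\e)}\leq C\e^s\|v\|_{H^s}$ for $0\leq s<\frac12$. By duality,~\eqref{e:layer} holds for $s<0$.

In general, use a dyadic partition of unity in $\rho$ to write $g=\sum_\e g_\e$, where $[g_\e]\leq C[g]$ and $g_\e$ is supported in $\{\e/2\leq\rho\leq2\e\}$. The sum converges in $L^1$, and in $H^s$ for $-\frac12<s<a-\frac12$. By (F2) and~\eqref{e:layer},
$$
\|\Pi_\omega g_\e\|_{L^2}\leq C[g](\omega\e)^{a-\frac12-s}(2+|\log\omega\e|)^{\kappa/2}\big(\omega m(1/\omega)\big)^{1/2}.
$$
Take $s$ slightly larger than $a-\frac12$ when $\omega\e\geq1$ and slightly smaller otherwise, and sum in $\e$.
\end{proof}

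\subsection{Chains of harmonic functions}
A \emph{chain} in a ball $B$ is a sequence $V_0,\dots,V_l\in H^1(\Omega\cap B)$ of harmonic functions such that, on $\pO\cap B$,
$$
V_0=0,\qquad \partial_\nu V_i=V_{i+1}\quad(0\leq i<l),
$$
where the normal derivative is taken in the weak sense. We first show that chains have no singularities off $\Sigma$.

\begin{lemma}\label{l:chamber}
Let $y\in\pO$, let $r$ be small with $B(y,r)\cap\Sigma=\emptyset$, and let $V_0,\dots,V_l$ be a chain in $B(y,r)$. Then $V_l$ and $\partial_\nu V_l$ are the restrictions, to $\Omega$ and $\pO$ respectively, of harmonic functions $\widetilde V$ and $F$ on $B(y,cr)$, and
$$
\sup_{B(y,cr)}\big(|\widetilde V|+r|F|+r^2|\nabla F|\big)\leq C_l\sum_{i=0}^lr^{i-l}\Big(r^{-d}\int_{\Omega\cap B(y,r)}V_i^2\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{l:scales} there is a conical ball $B(q,R)\subset B(y,r)$ with $R\asymp r$ and $|y-q|\leq R/4$. Since $q\notin\Sigma$, the cone $\cone=\cone_q$ is a chamber of a finite reflection group $W$. Translate and rescale so that $q=0$ and $R=1$, multiplying $V_i$ by $R^i$. Let $\Phi$ be the set of unit normals to the mirrors of $W$, oriented to be positive on $\cone$. Define operators $D_i$ of order $i$ by
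$$
D(z):=\prod_{\beta\in\Phi}(1-z\partial_\beta)=\sum_{i\geq0}z^iD_i .
$$
We claim that if $\psi$ is smooth and odd under every reflection in $W$, then
\begin{equation}\label{e:gaudin}
\partial_\nu D_i\psi=D_{i+1}\psi\quad\text{on }\partial\cone,\qquad i\geq0 .
\end{equation}
Indeed, let $n\in\Phi$ be the inward normal to a wall of $\cone$. The reflection in this wall permutes $\Phi\setminus\{n\}$, so $\varphi:=\prod_{\beta\neq n}(1-z\partial_\beta)\psi$ is odd under it. On the wall we thus have $\varphi=\partial_n^2\varphi=0$, and so $D(z)\psi=-z\partial_n\varphi=z\partial_\nu D(z)\psi$. Comparing coefficients gives~\eqref{e:gaudin}.

We now construct odd harmonic functions $\psi_0,\dots,\psi_l$ on $B(0,1)$ with
$$
V_k=\sum_{i=0}^kD_i\psi_{k-i}\quad\text{on }\cone\cap B(0,1),\qquad 0\leq k\leq l.
$$
Given $\psi_0,\dots,\psi_{k-1}$, set $\psi_k:=V_k-\sum_{i\geq1}D_i\psi_{k-i}$ on $\cone\cap B(0,1)$. This function is harmonic and locally $H^1$ up to $\partial\cone$. It vanishes on $\partial\cone$: for $k=0$ by assumption, and for $k\geq1$ because~\eqref{e:gaudin} gives $V_k=\partial_\nu V_{k-1}=\sum_{i\geq0}D_{i+1}\psi_{k-1-i}$ there. Its odd extension is therefore harmonic in $B(0,1)$. Finally, put $\widetilde V:=\sum_{i\geq0}D_i\psi_{l-i}$ and $F:=\sum_{i\geq0}D_{i+1}\psi_{l-i}$. The bounds follow from interior estimates for the $\psi_k$ on a decreasing sequence of balls containing $B(0,\frac12)$.
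\end{proof}

Next we estimate chains near $\Sigma$.

\begin{lemma}\label{l:local}
Let $B$ be a conical ball and $\chi\in C_c^\infty(B)$. There is $C$ such that the following holds for every chain $V_0,\dots,V_l$ in $B$ with $l\leq N$ and $\sum_i\|V_i\|_{L^2(\Omega\cap B)}\leq1$.
\begin{enumerate}
\item $\|\chi V_l\|_{H^1(\Omega)}\leq C$, and if $\Omega$ is convex then $|V_l|\leq C\rho^{\gamma-l}$ on $\Omega\cap\supp\chi$.
\item If $l<N$, then $\|\chi\partial_\nu V_l\|_{H^{1/2}(\pO)}\leq C$.
\item If $l=N$, then $[\chi\partial_\nu V_N]\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
All estimates below are on balls $B'\Subset B$ concentric with $B=B(p,r)$. These contain $\supp\chi$ and may shrink from one step to the next. By Lemma~\ref{l:chamber}, $\partial_\nu V_l$ is a locally Lipschitz function $g$ on $\pO\setminus\Sigma$. We estimate this function. Once we know that $\chi g\in L^1\cap H^{-1/2}$, it coincides with the weak normal derivative $\chi\partial_\nu V_l$, because $\Sigma$ has codimension two and so smooth functions vanishing near $\Sigma$ are dense in $H^1(\Omega)$.

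\smallskip
\noindent Step 1: $\Omega$ is not convex.
Here $l=N=0$, and (1) is Caccioppoli's inequality. By (F1), $|V_0|\leq Ch_p(\cdot-p)$ on $B'$. We apply Lemma~\ref{l:chamber} at scale $\e$ around each point of $\pO\cap\{\e\leq\rho\leq2\e\}$ and integrate. For small $\e$ this gives
$$
\int_{\pO\cap\{\e\leq\rho\leq2\e\}}\big(|\chi g|^2+\rho^2|\nabla(\chi g)|^2\big)dS\leq C\e^{-3}\int_{\Omega\cap B'\cap\{\rho\leq3\e\}}V_0^2\leq C\frac{m(\e)}{\e},
$$
where the last step is Lemma~\ref{l:mass}. For $\e$ bounded below, Lemma~\ref{l:chamber} at a fixed scale suffices. This proves (3).

\smallskip
\noindent Step 2: $\Omega$ is convex.
Now $\Sigma$ is the union of the edges $E$ whose angle $\alpha_E$ is not in $\EE$, and $\gamma\leq\pi/\alpha_E$ for each of them. In polar coordinates $(r_E,\theta_E)$ about the affine span of $E$, the polytope lies in the wedge $\{|\theta_E|<\alpha_E/2\}$. By Hoffman's error bound for linear inequalities~\cite{Hof}, $r_E\asymp\dist(\cdot,E)$ on $\overline\Omega$. Hence $\rho\asymp\min_Er_E$.

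Suppose that $v$ is harmonic in $\Omega\cap B'$, bounded in $L^2$, and vanishes on $\pO\cap B'$. Then $|v|$, extended by zero, is subharmonic. Comparing it with a harmonic function on the wedge and using (F1) there, we get on a smaller ball
\begin{equation}\label{e:dirichlet}
|v|\leq Cr_E^{\pi/\alpha_E}\quad\text{for every }E\subset\Sigma,\qquad\text{and so}\quad|v|\leq C\rho^\gamma .
\end{equation}
Together with Caccioppoli's inequality, this proves (1) for $l=0$.

Assume that (1) holds for $V_0,\dots,V_l$. Lemma~\ref{l:chamber} at scale $\rho$ gives
\begin{equation}\label{e:pointwise}
|g|+\rho|\nabla g|\leq C\rho^{s},\qquad s:=\gamma-l-1 .
\end{equation}
If $l=N$, then $s=a-1$. This gives (3), since $\pO\cap\{\rho\leq2\e\}$ has area $O(\e)$. If $l<N$, then $s>0$. The dyadic piece of $\chi g$ at $\rho\asymp\e$ has $L^2$ norm $O(\e^{s+1/2})$ and $H^1$ norm $O(\e^{s-1/2})$. Its $H^{1/2}$ norm is therefore $O(\e^s)$, and (2) follows.

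It remains to prove (1) for a further member $V_{l+1}$ of the chain, when $l<N$. Let $V':=\HH(\chi'g)$, where $\chi'$ is a cutoff equal to $1$ on a smaller ball. By (2), $V'$ is bounded in $H^1(\Omega)$. Since $0<s<\pi/\alpha_E$, the harmonic function $r_E^s\cos(s\theta_E)$ is comparable to $r_E^s$ on $\overline\Omega$. By~\eqref{e:pointwise} and the maximum principle, $|V'|\leq Cr_E^s$ for every $E\subset\Sigma$. The difference $V_{l+1}-V'$ vanishes on the boundary where $\chi'=1$, so~\eqref{e:dirichlet} and Caccioppoli's inequality apply to it. This completes the induction.
\end{proof}

Fix $x\in\Omega$ and let $G>0$ be the Dirichlet Green function of $\Omega$ with pole $x$. Define
\begin{equation}\label{e:U}
U_0:=-G,\qquad U_{l+1}:=\HH(\partial_\nu U_l)\quad(0\leq l<N),\qquad f_x:=\partial_\nu U_N .
\end{equation}
By Lemma~\ref{l:local} and a partition of unity, these are well defined, $U_0,\dots,U_N$ is a chain in every ball not containing $x$ in its closure, and $[f_x]<\infty$. The $L^2$ norms of the $U_l$ near $\pO$ are bounded locally uniformly in $x$. Since $\partial_\nu U_0$ is the Poisson kernel $P_x$,
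\begin{equation}\label{e:coeff}
\langle f_x,\phi_j\rangle=\sigma_j^Nu_j(x).
\end{equation}

\subsection{The homogeneous model}\label{s:model}
On the product of a wedge $\{|\theta|<\alpha/2\}$ with $\R^{d-2}$, let $\rho$ be the distance to the edge, and suppose that $\gamma=\pi/\alpha$ is not an integer. For $0\leq l\leq N=\lfloor\gamma\rfloor$ set
\begin{equation}\label{e:wedge}
V_l^0:=c_l\rho^{\gamma-l}\cos\big((\gamma-l)\theta\big),\qquad c_0=-1,\quad c_{l+1}=-c_l\frac{(\gamma-l)\sin((\gamma-l)\alpha/2)}{\cos((\gamma-l-1)\alpha/2)} .
\end{equation}
This is a chain; compare~\cite[Section 4]{GW}. Since $0<(\gamma-l)\alpha/2\leq\pi/2$, with equality only for $l=0$,
\begin{equation}\label{e:sign}
\partial_\nu V_N^0=c\rho^{a-1},\qquad(-1)^Nc>0 .
\end{equation}

We now choose a point $p\in\Sigma$ and a model chain $V^0$ on $\cone_p$. If $\Omega$ is convex, $p$ is an interior point of an edge of angle $\alpha_*$ and $V^0$ is given by~\eqref{e:wedge}. If $\Omega$ is not convex, $p$ is the point $p_0$ in the definition of $\kappa$ and $V_0^0:=-h_p$. In both cases $V_l^0$ is homogeneous of degree $\mu-l$, where $\mu:=\mu(p)$. We put $f^0:=\partial_\nu V_N^0$, take $p$ as the origin, and write $T_tg(y):=g(ty)$.

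\begin{lemma}\label{l:blowup}
There is $b>0$ such that $U_l^\delta:=\delta^{l-\mu}T_\delta U_l\to bV_l^0$ in $L^2$ on bounded subsets of $\cone_p$ as $\delta\to0$, for $0\leq l\leq N$.
\end{lemma}

\begin{proof}
For $l=0$ this follows from (F1), with $b=\lim_{y\to0}G(y)/h_p(y)$ and $h_p=-V_0^0$. If $l\geq1$, then $\Omega$ is convex and $\mu=\gamma$. By Lemma~\ref{l:local}, $|U_l^\delta|\leq C\rho^{\gamma-l}$ on $\cone_p\cap B(0,c/\delta)$. By Lemma~\ref{l:chamber}, along a subsequence $U_l^\delta$ converges smoothly up to the boundary away from the edge. By induction on $l$, the limit has the same boundary values as $bV_l^0$. The difference is harmonic, vanishes on $\partial\cone_p$ and is $O(\rho^{\gamma-l})$. It is therefore zero by (F1). Dominated convergence finishes the proof.
\end{proof}

\begin{lemma}\label{l:nondegenerate}
There is $K$ such that, for each $r>0$ and all small $\e$,
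$$
\int_{\partial\cone_p\cap B(0,r)\cap\{\e/K\leq\rho\leq K\e\}}|f^0|^2dS\geq c_r\frac{m(\e)}{\e}.
$$
\end{lemma}

\begin{proof}
In the convex case this is~\eqref{e:sign}. In the other case $|f^0|=|\partial_\nu h_p|$. Take a maximal $\e$-separated set of points $q\in\Sigma\cap B(0,r/2)$. Since the edges have codimension two, each $B(q,\e)$ contains a ball of radius $c\e$, centered on a facet and at distance at least $c\e$ from all edges, in which $\cone_p$ is a half-space. By the Hopf lemma, Harnack's inequality and (F1),
$$
|\partial_\nu h_p|\geq c\e^{-1}\sup_{B(q,2\e)}h_p
$$
on the part of the boundary in the concentric ball of half the radius. The integral of $|f^0|^2$ over that part is thus at least $c\e^{-3}\int_{B(q,2\e)}h_p^2$. Sum over $q$ and apply Lemma~\ref{l:mass}. By the choice of $p$, the exponents of $\cone_p$ in that lemma are $\gamma$ and $\kappa$.
\end{proof}

\section{Estimates in spectral windows of bounded length}\label{s:windows}

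In this section we upgrade the dyadic bound~\eqref{e:dyadic} to two-sided bounds on
$$
Q_\lambda(g):=\|(\Lambda-\lambda-i)^{-1}g\|_{L^2}=\Big(\sum_j\frac{|\langle g,\phi_j\rangle|^2}{1+(\sigma_j-\lambda)^2}\Big)^{1/2},\qquad g\in H^{-1/2}(\pO).
$$
We take a point of $\pO$ as the origin, write $B_r:=B(0,r)$, and assume that $B_{8r}$ is a conical ball.

\subsection{Dilations move spectral windows}

\begin{lemma}\label{l:dilate}
Let $\chi\in C_c^\infty(B_r)$ and $0<t\leq2$. Then for all $\lambda\in\R$ and $g\in H^{-1/2}(\pO)$,
$$
Q_{t\lambda}(\chi T_tg)\leq CQ_\lambda(g),
$$
where $C$ is locally uniform in $t\in(0,2]$.
\end{lemma}

\begin{proof}
The operator $S:=\chi T_t$ is bounded on $H^s(\pO)$ for $|s|\leq\frac12$. We claim that $\mathcal B:=\Lambda S-tS\Lambda$ is bounded on $L^2$. Let $w,v\in H^{1/2}$, and put $U:=T_t\HH w$ and $V:=\HH v$. Both are harmonic in $\Omega\cap B_{2r}$, and $\partial_\nu U=tT_t\Lambda w$. Hence
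$$
\langle\mathcal Bw,v\rangle=\int_\Omega\nabla(\chi U)\cdot\nabla V-\nabla U\cdot\nabla(\chi V).
$$
For $r<r'<2r$, the truncated cone $\mathcal D:=\Omega\cap B_{r'}$ is a Lipschitz domain. The right side equals $\langle[\Lambda^{\mathcal D},\chi]U,V\rangle_{L^2(\partial\mathcal D)}$, where $\Lambda^{\mathcal D}$ is the DtN map of $\mathcal D$. By (F3) it is at most $C\|U\|_{L^2(\partial\mathcal D)}\|V\|_{L^2(\partial\mathcal D)}$. The constant is uniform in $r'$, since these domains are dilates of one another. By Fubini's theorem we can choose $r'$ so that the norms of $U$ and $V$ on the spherical part of $\partial\mathcal D$ are at most $C\|\HH w\|_{L^2(\Omega)}$ and $C\|\HH v\|_{L^2(\Omega)}$. The first part of (F3) now gives the claim.

Let $z:=\lambda+i$ and $w:=(\Lambda-z)^{-1}g\in H^{1/2}$. Then $(\Lambda-tz)Sw=tSg+\mathcal Bw$, so
$$
t(\Lambda-tz)^{-1}Sg=Sw-(\Lambda-tz)^{-1}\mathcal Bw .
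$$
The norm of the right side is at most $C\|w\|_{L^2}=CQ_\lambda(g)$, and that of the left side is comparable to $Q_{t\lambda}(Sg)$.
\end{proof}

\subsection{An upper bound for chains}

\begin{lemma}\label{l:upper}
Let $\chi\in C_c^\infty(B_r)$. For every chain $V_0,\dots,V_N$ in $B_{8r}$ and all $\lambda\geq2$,
$$
Q_\lambda(\chi\partial_\nu V_N)\leq C\,m(1/\lambda)^{1/2}\sum_l\|V_l\|_{L^2(\Omega\cap B_{8r})}.
$$
\end{lemma}

\begin{proof}
Normalize the sum on the right to be $1$. Put $f:=\partial_\nu V_N$ and $A:=y\cdot\nabla$. Let $\tilde\chi\in C_c^\infty(B_{4r})$ equal $1$ on $B_{2r}$.

\smallskip
\noindent Step 1: $[\tilde\chi f]+[\tilde\chi Af]\leq C$.
The first bound is Lemma~\ref{l:local}. For $1<t\leq\frac54$, the functions
$$
\frac{t^lT_tV_l-V_l}{t-1},\qquad0\leq l\leq N,
$$
form a chain in $B_{4r}$. They are bounded in $L^2$ uniformly in $t$, by part (1) of Lemma~\ref{l:local}. By part (3), $[\tilde\chi(t^{N+1}T_tf-f)/(t-1)]\leq C$. Off $\Sigma$, $f$ is locally the restriction of a smooth function. So the quotients converge there, together with their tangential gradients, to $(A+N+1)f$ as $t\to1$. Fatou's lemma gives the second bound.

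\smallskip
\noindent Step 2: An averaged estimate.
If $[g]\leq1$, then
\begin{equation}\label{e:average}
\frac1\lambda\int_{\lambda/2}^\lambda Q_\xi(g)^2\,d\xi\leq C\,m(1/\lambda).
\end{equation}
Indeed, by~\eqref{e:dyadic} the terms with $\lambda/4\leq\sigma_j\leq2\lambda$ contribute at most $\pi\lambda^{-1}\sum|\langle g,\phi_j\rangle|^2\leq Cm(1/\lambda)$. The other terms contribute at most $C\sum_\omega\omega m(1/\omega)(\lambda+\omega)^{-2}$, which is $O(m(1/\lambda))$ because $0<a<1$.

\smallskip
\noindent Step 3: Removing the average.
We have $\partial_tT_tf=t^{-1}T_tAf$ off $\Sigma$. Integration by parts in $t$ gives
$$
\chi f=\int_1^2\chi T_t(\tilde\chi f)\,dt-\int_1^2\frac{2-t}{t}\,\chi T_t(\tilde\chi Af)\,dt .
$$
This holds pointwise off $\Sigma$, and hence in $L^1\cap H^{-1/2}$ by Step 1 and Lemma~\ref{l:dyadic}. By Lemma~\ref{l:dilate},
$$
Q_\lambda(\chi f)\leq C\int_1^2\big(Q_{\lambda/t}(\tilde\chi f)+Q_{\lambda/t}(\tilde\chi Af)\big)dt ,
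$$
and we conclude by the Cauchy--Schwarz inequality and~\eqref{e:average}.
\end{proof}

\subsection{A lower bound for the model}
Now let the origin be the point $p$ chosen in Section~\ref{s:model}.

\begin{lemma}\label{l:lower}
Let $\chi\in C_c^\infty(B_r)$ equal $1$ on $B_{r/2}$. Then $Q_\lambda(\chi f^0)^2\geq c\,m(1/\lambda)$ for all large $\lambda$.
\end{lemma}

\begin{proof}
Let $\chi_1\in C_c^\infty(B_{r/2})$ equal $1$ near $0$, and put $g:=\chi_1f^0$. By Lemma~\ref{l:local}, $[g]<\infty$.

\smallskip
\noindent Step 1: A lower bound on long intervals.
Let $\vartheta\in C_c^\infty(0,\infty)$ be nonnegative and equal to $1$ on $[1/K,K]$, and put $\psi:=\vartheta(\rho/\e)g$. For small $\e$, Lemma~\ref{l:nondegenerate} and~\eqref{e:layer} give
$$
\langle g,\psi\rangle\geq c\,m(\e)/\e,\qquad\|\psi\|_{L^2}^2\leq C\,m(\e)/\e .
$$
By~\eqref{e:dyadic},~\eqref{e:layer} and (F2), for $|s|<\frac12$,
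$$
|\langle\Pi_\omega g,\psi\rangle|\leq C_s(\omega\e)^{\frac12-a-s}(2+|\log\omega\e|)^{\kappa/2}\,m(\e)/\e .
$$
Take $s$ slightly above $\frac12-a$ when $\omega\e\geq1$ and slightly below it otherwise. We find $R$, independent of $\e$, such that the frequencies with $\omega\e\notin[1/R,R]$ contribute at most half of $\langle g,\psi\rangle$. By the Cauchy--Schwarz inequality,
$$
\sum_{1/R\leq\omega\e\leq R}\|\Pi_\omega g\|_{L^2}^2\geq c\,m(\e)/\e .
$$
With $\e=4R/\lambda$, the eigenvalues that occur here lie in $[\lambda/(8R^2),\lambda/2]$ when $\lambda$ is large. Therefore
\begin{equation}\label{e:longLower}
\int_{1/(16R^2)}^1Q_{t\lambda}(g)^2\,dt\geq c\,m(1/\lambda).
\end{equation}

\smallskip
\noindent Step 2: Homogeneity.
For $t\leq1$ we have $\chi_1T_t(\chi f^0)=t^{\mu-N-1}g$. Lemma~\ref{l:dilate} then gives $Q_{t\lambda}(g)\leq CQ_\lambda(\chi f^0)$, uniformly for $1/(16R^2)\leq t\leq1$. Inserting this into~\eqref{e:longLower} proves the lemma.
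\end{proof}

\section{Eigenfunctions on Coxeter polytopes}\label{s:coxeter}

In this section $\Omega$ is a Coxeter polytope. We show that each eigenspace has an orthonormal basis of functions that satisfy a second differential equation, with a large eigenvalue. Let $E_\sigma$ be the space of Steklov eigenfunctions with eigenvalue $\sigma$, with the inner product of $L^2(\pO)$.

\begin{lemma}\label{l:smooth}
Every $u\in E_\sigma$ is smooth on $\overline\Omega$, and
$$
\sup_\Omega|\nabla^lu|\leq C_l(1+\sigma)^{l+\frac{d+1}2}\|u\|_{L^2(\pO)}.
$$
\end{lemma}

\begin{proof}
Let $\cone$ be a tangent cone of $\Omega$, $W$ its Weyl group, and $B$ the unit ball. We claim that if $\tau\geq0$ is small, then every harmonic $u\in H^1(\cone\cap B)$ with $\partial_\nu u=\tau u$ on $\partial\cone\cap B$ has a harmonic extension to $B$ whose $H^1$ norm is at most $C\|u\|_{H^1(\cone\cap B)}$.

For a wall of $\cone$ with inward unit normal $n$ and reflection $s$, let
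$$
\mathcal R_sv(y):=v(sy)-\tau\int_0^{2y\cdot n}v(y-tn)\,dt .
$$
By a theorem of Gutkin~\cite{Gut} (see also~\cite[Section 3]{EOS}), the map $s\mapsto\mathcal R_s$ extends to a representation $w\mapsto\mathcal R_w$ of $W$ on continuous functions. The operators $\mathcal R_s$ commute with $\Delta$. They act on $H^1(B)$, where they differ from $v\mapsto v\circ s$ by $O(\tau)$ in norm. Put $\mathcal T:=|W|^{-1}\sum_w\mathcal R_w$, and let $X$ be the space of $W$-invariant harmonic functions in $H^1(B)$. For $Y\in X$, the function $\mathcal TY$ is harmonic in $B$ and $\|\mathcal TY-Y\|_{H^1}\leq C\tau\|Y\|_{H^1}$. Differentiating $\mathcal R_s\mathcal TY=\mathcal TY$ in the direction $n$ on the wall shows that $\partial_\nu\mathcal TY=\tau\mathcal TY$ on $\partial\cone\cap B$.

For $v\in H^1(\cone\cap B)$, let $Jv\in X$ be the harmonic function that agrees on $\partial B$ with the $W$-invariant extension of $v$. Then $J\mathcal T=I+O(\tau)$ on $X$, so we can solve $J\mathcal TY=Ju$ with $\|Y\|_{H^1}\leq C\|u\|_{H^1}$. The function $v:=u-\mathcal TY$ vanishes on $\cone\cap\partial B$ and satisfies the Robin condition on the walls. Hence
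$$
\int_{\cone\cap B}|\nabla v|^2=\tau\int_{\partial\cone\cap B}v^2\leq C\tau\int_{\cone\cap B}|\nabla v|^2 ,
$$
and $v=0$ for small $\tau$. This proves the claim.

By Lemma~\ref{l:scales}, each boundary point lies in the concentric half of a conical ball of radius $R\asymp(1+\sigma)^{-1}$ with $\tau=\sigma R$ small. We rescale, and apply the claim and interior estimates. Since $\|u\|_{H^1(\Omega)}\leq C(1+\sigma)^{1/2}\|u\|_{L^2(\pO)}$, this gives the stated bound on $\pO$. The maximum principle extends it to $\Omega$.
\end{proof}

The linear parts of the reflections in the facets of $\Omega$ generate a finite group $W_0$ (\cite{Cox}, \cite[Chapter 6]{Dav}).

\begin{lemma}\label{l:symmetric}
Let $\pp$ be a real, homogeneous, $W_0$-invariant polynomial of even degree. Then $\pp(\partial)$ maps $E_\sigma$ to itself and is symmetric on it.
\end{lemma}

\begin{proof}
Let $F$ be an open facet. The polynomial $\pp$ is even in the variable normal to $F$. So on harmonic functions $\pp(\partial)$ agrees with an operator $\pp_F$ that has constant real coefficients, is homogeneous of even order, and involves only derivatives parallel to $F$. It follows that $\pp(\partial)$ preserves the Robin condition on every facet. By Lemma~\ref{l:smooth} it preserves $E_\sigma$.

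Let $\varphi\in C_c^\infty(F)$. We claim that $\varphi$ lies in the domain of every power of $\Lambda$. Set $V_0:=\HH\varphi$ and $V_{l+1}:=\HH\partial_\nu V_l$, and suppose that $V_0,\dots,V_l\in H^1(\Omega)$. Then $\partial_\nu V_l$ is smooth on $F$ by elliptic regularity. Away from $\supp\varphi$ the $V_i$ form a chain, so $\partial_\nu V_l$ is Lipschitz there by Lemma~\ref{l:chamber}. Hence $V_{l+1}\in H^1(\Omega)$, and the claim follows.

Thus the components $\varphi_\sigma\in E_\sigma$ of $\varphi$ have norm $O(\sigma^{-\infty})$. By Lemma~\ref{l:smooth}, $\HH\varphi=\sum_\sigma\varphi_\sigma$ in $C^\infty(\overline\Omega)$. The boundary value of $\pp(\partial)\HH\varphi$ is $\pp_F\varphi$ on $F$ and $0$ on the other facets. For $v\in E_\sigma$ we therefore have
$$
\langle\pp(\partial)\varphi_\sigma,v\rangle=\int_F(\pp_F\varphi)v=\int_F\varphi\,\pp_Fv=\langle\varphi_\sigma,\pp(\partial)v\rangle .
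$$
As $F$ and $\varphi$ vary, the functions $\varphi$ span a dense subspace of $L^2(\pO)$, so the $\varphi_\sigma$ span $E_\sigma$.
\end{proof}

Let $\pp_1,\dots,\pp_n$ be real homogeneous generators of the algebra of polynomials invariant under $W_0$ and $-I$. Their degrees $m_i\geq2$ are even. By Lemma~\ref{l:symmetric}, each $E_\sigma$ has a real orthonormal basis of joint eigenfunctions of the commuting operators $\pp_i(\partial)$.

\begin{lemma}\label{l:large}
Let $0\neq u\in E_\sigma$ satisfy $\pp_i(\partial)u=b_iu$ for all $i$. If $\sigma$ is large, then $|b_i|\geq(c\sigma)^{m_i}$ for some $i$.
\end{lemma}

\begin{proof}
Put $\tau:=1+\max_i|b_i|^{1/m_i}$ and $M_l:=\sup_\Omega|\nabla^lu|$. The invariants of a finite group separate its orbits, so the $\pp_i$ have no common zero in $\mathbb C^d\setminus\{0\}$. By the Nullstellensatz, there is $k\geq\max_i m_i$ such that every monomial of degree $k$ lies in the ideal they generate. Hence $M_k\leq C\sum_i\tau^{m_i}M_{k-m_i}$. We also have the interpolation inequality
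$$
M_l\leq C\big(\e^{k-l}M_k+\e^{-l}M_0\big),\qquad 0\leq l<k,\quad0<\e\leq1 .
$$
Taking $\e$ to be a small multiple of $1/\tau$, we obtain $M_k\leq C\tau^kM_0$ and then $M_1\leq C\tau M_0$. On the other hand, $|u|$ attains its maximum on $\pO$, where $|\nabla u|\geq\sigma|u|$. Thus $\sigma M_0\leq M_1$, and so $\sigma\leq C\tau$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The statements about $\gamma$ and $\kappa$ are in Lemma~\ref{l:basic}. Let $x$ range over a compact subset of $\Omega$. Cover $\pO$ by finitely many balls $B(q,r)$ such that $B(q,8r)$ is conical and at a positive distance from that subset. Applying Lemma~\ref{l:upper} to the chain~\eqref{e:U} and summing over a partition of unity, we get
\begin{equation}\label{e:Qupper}
Q_\lambda(f_x)^2\leq C\,m(1/\lambda),\qquad\lambda\geq2 .
\end{equation}
Since $\lambda^{-2N}m(1/\lambda)\asymp\lambda^{-2\gamma}(\log\lambda)^\kappa$, this and~\eqref{e:coeff} give the upper bound in~\eqref{e:main}.

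For the lower bound, fix $x$ and take the point $p$ of Section~\ref{s:model} as the origin. Let $\chi$ be as in Lemma~\ref{l:lower}. For small $\delta$, the functions $U_l^\delta-bV_l^0$ form a chain in $B_{8r}$. Their $L^2$ norms tend to zero as $\delta\to0$, by Lemma~\ref{l:blowup}. Moreover $\partial_\nu U_N^\delta=\delta^{N+1-\mu}T_\delta f_x$. By Lemmas~\ref{l:upper} and~\ref{l:lower}, we can therefore fix $\delta$ so small that, for all large $\lambda$,
$$
\delta^{N+1-\mu}Q_\lambda(\chi T_\delta f_x)\geq\tfrac b2\,Q_\lambda(\chi f^0)\geq c\,m(1/\lambda)^{1/2}.
$$
By Lemma~\ref{l:dilate}, the left side is at most $C_\delta Q_{\lambda/\delta}(f_x)$. Hence
\begin{equation}\label{e:Qlower}
Q_\lambda(f_x)^2\geq c\,m(1/\lambda)\quad\text{for all large }\lambda .
\end{equation}
It remains to discard the tails of the sum defining $Q_\lambda(f_x)^2$. By~\eqref{e:Qupper}, each interval of length $1$ in $[\lambda/2,\infty)$ contributes at most $Cm(1/\lambda)$ to $\sum_j|\langle f_x,\phi_j\rangle|^2$. So the terms with $\sigma_j\geq\lambda/2$ and $|\sigma_j-\lambda|>L$ contribute at most $Cm(1/\lambda)/L$ to $Q_\lambda(f_x)^2$. By~\eqref{e:dyadic}, the terms with $\sigma_j<\lambda/2$ contribute at most
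$$
C\lambda^{-2}\sum_{\omega\leq\lambda}\omega m(1/\omega)=o(m(1/\lambda)),
$$
because $a<1$. For $L$ large,~\eqref{e:Qlower} thus gives $\sum_{|\sigma_j-\lambda|\leq L}|\langle f_x,\phi_j\rangle|^2\geq c\,m(1/\lambda)$. We conclude by~\eqref{e:coeff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:coxeter}]
Choose the $u_j$ to be joint eigenfunctions of the operators $\pp_i(\partial)$. We may assume that $\sigma=\sigma_j$ is large, since finitely many eigenvalues are covered by increasing $C$. Let $i$ be given by Lemma~\ref{l:large}. If $B(y,R/\sigma)\subset\Omega$, the interior estimates for harmonic functions give
\begin{equation}\label{e:gain}
|u_j(y)|=|b_i|^{-1}|\pp_i(\partial)u_j(y)|\leq CR^{-m_i}\sup_{B(y,R/\sigma)}|u_j| .
\end{equation}
Fix $R$ so that $CR^{-m_i}\leq\frac12$ for all $i$, and iterate~\eqref{e:gain} $\lfloor\sigma\dist(x,\pO)/R\rfloor$ times. By Lemma~\ref{l:smooth},
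$$
|u_j(x)|\leq C\sigma^{\frac{d+1}2}e^{-c\sigma\dist(x,\pO)}.
$$
Since $\dim E_\sigma=O(\sigma^{d-1})$, the Cauchy--Schwarz inequality gives the stated bound for every normalized $u\in E_\sigma$.

Suppose that $u_j$ does not change sign in a ball $B(y,2R/\sigma)\subset\Omega$. Then $u_j(y)\neq0$, and Harnack's inequality bounds the supremum in~\eqref{e:gain} by $C_d|u_j(y)|$. For $R$ large this contradicts~\eqref{e:gain}. For every $x\in\overline\Omega$, the set $\Omega\cap B(x,CR/\sigma)$ contains a ball of radius $2R/\sigma$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nodal}]
By Theorem~\ref{t:coxeter}, (1) implies (2) and (3). Suppose that (1) fails. Then (2) fails by~\eqref{e:individual}. Let $x\in\Omega$ and let $B\Subset\Omega$ be a ball centered at $x$. By Theorem~\ref{t:main}, for large $\lambda$,
$$
\sum_{|\sigma_j-\lambda|\leq L}\|u_j\|_{L^2(B)}^2\leq C\sum_{|\sigma_j-\lambda|\leq L}|u_j(x)|^2 ,
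$$
and both sums are positive and independent of the basis. So some $j$ in the window satisfies $0<\|u_j\|^2_{L^2(B)}\leq C|u_j(x)|^2$. By the interior gradient estimate, $u_j$ has no zero in $B(x,r)$, with $r$ independent of $\lambda$. This proves the last statement and shows that (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:curved}]
In this proof $\gamma:=\pi/\alpha$, $N:=\lfloor\gamma\rfloor$ and $a:=\gamma-N$. We write $\Sigma$ for the curved edge near $p$, $\rho$ for the distance to it, and $\alpha(q)$ for the angle at $q\in\Sigma$. Suppose that the sum converges for some $s>\gamma-\frac12$. We may assume that $s<N+\frac12$. Then $P_x$ lies in the domain of $\Lambda^s$. By (F2), the chain~\eqref{e:U} is well defined and $f_x\in H^{s-N}(\pO)$, where $|s-N|<\frac12$. Fix
$$
0<\eta<\min\big(a,\,1-a,\,s-\gamma+\tfrac12\big).
$$
We work in neighborhoods of $p$, shrinking them finitely many times, on which $|\pi/\alpha(q)-\gamma|<\eta/2$.

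\smallskip
\noindent Step 1: Growth of the Green function.
Let $M(q,r):=\sup_{\Omega\cap B(q,r)}G$. Suppose that $q_n\to q$ in $\Sigma$ and $r_n\to0$. By (F1), the functions $G(q_n+r_n\,\cdot)/M(q_n,r_n)$ converge locally uniformly to the positive harmonic function on the tangent wedge at $q$ that vanishes on its boundary and has supremum $1$ on the unit ball. Hence $M(q,2r)/M(q,r)\to2^{\pi/\alpha(q)}$ uniformly as $r\to0$. For small $r\leq R$ it follows that
\begin{equation}\label{e:growth}
c(R/r)^{\gamma-\eta}\leq M(q,R)/M(q,r)\leq C(R/r)^{\gamma+\eta}.
\end{equation}

\smallskip
\noindent Step 2: Growth of the chain.
We claim that
\begin{equation}\label{e:curvedChain}
\sup_{\Omega\cap B(q,r)}|U_l|\leq Cr^{-l}M(q,r),\qquad0\leq l\leq N .
\end{equation}
This is trivial for $l=0$. Assume it for $U_0,\dots,U_l$, with $l<N$. Let $y\in\pO$ and let $q_y\in\Sigma$ be a nearest point. Schauder estimates on the smooth faces at scale $\rho=\rho(y)$, applied in turn to $U_0,\dots,U_l$, give
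$$
|U_{l+1}(y)|=|\partial_\nu U_l(y)|\leq C\rho^{-l-1}M(q_y,\rho).
$$
Since $\gamma-\eta>l+1$, this and~\eqref{e:growth} give $|U_{l+1}|\leq CR^{-l-1}M(q,R)$ on $\pO\cap B(q,R)$. By (F1), the harmonic measure of $\pO\setminus B(q,R)$ seen from a point of $\Omega\cap B(q,r)$ is at most $CM(q,r)/M(q,R)$. Let $\chi$ be a cutoff to a small neighborhood of $p$, equal to $1$ near $p$. Summing over $R=r,2r,4r,\dots$, we get on $\Omega\cap B(q,r)$
$$
|\HH(\chi U_{l+1})|\leq C\sum_RR^{-l-1}M(q,r)\leq Cr^{-l-1}M(q,r).
$$
By (F1), $|U_{l+1}-\HH(\chi U_{l+1})|\leq CG$ near $p$. This proves~\eqref{e:curvedChain}.

\smallskip
\noindent Step 3: Blow-up.
With $q_n$ and $r_n$ as in Step 1, consider the functions $r_n^lU_l(q_n+r_n\,\cdot)/M(q_n,r_n)$. By~\eqref{e:growth},~\eqref{e:curvedChain} and Schauder estimates, a subsequence converges smoothly up to the faces, away from the edge. The limit tends to zero at the edge and is $O(|y|^{\gamma+\eta-l})$ at infinity. For $l\geq1$ this exponent is less than $\pi/\alpha(q)$. As in Lemma~\ref{l:blowup}, induction on $l$ and (F1) identify the limit as the function $V_l^0$ of~\eqref{e:wedge} for the angle $\alpha(q)$. By~\eqref{e:sign} and~\eqref{e:growth}, we conclude that for $y\in\pO\setminus\Sigma$ close enough to $p$,
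$$
(-1)^Nf_x(y)\geq c\rho^{-N-1}M(q_y,\rho)\geq c\rho^{a-1+\eta}.
$$
Test this against $\psi:=\chi\vartheta(\rho/\e)$, where $\chi\geq0$ is supported close to $p$ with $\chi(p)=1$, and $0\leq\vartheta\in C_c^\infty(0,\infty)$ is not zero. As in the proof of~\eqref{e:layer}, $\|\psi\|_{H^{N-s}}\leq C\e^{\frac12+s-N}$. Therefore
$$
c\e^{a+\eta}\leq|\langle f_x,\psi\rangle|\leq C\e^{\frac12+s-N}
$$
for all small $\e$. This forces $s\leq\gamma-\frac12+\eta$, contrary to the choice of $\eta$. The last statement of the theorem follows from the counting bound in (F2).
\end{proof}

Finally, we show that the upper bound in~\eqref{e:individual} is attained in every dimension.

\begin{lemma}\label{l:prism}
Let $\Omega=\Omega'\times(0,1)^{d-2}$, where $d\geq3$ and $\Omega'$ is a convex polygon with a non-exceptional angle. Then $\{\phi_j\}$ can be chosen so that $\limsup_j\sigma_j^\gamma|u_j(x)|>0$ for all $x\in\Omega$.
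\end{lemma}

\begin{proof}
The Robin Laplacian with parameter $\sigma$ separates. Its kernel, which is the Steklov eigenspace, is thus spanned by products of Robin eigenfunctions of the $d-1$ factors whose eigenvalues sum to zero. If two such products have different eigenvalues in one factor, then they have different eigenvalues in at least two factors, and so they are orthogonal in $L^2(\pO)$. We may therefore choose the $u_j$ to be products, with $\partial_{y_i}^2u_j=-\tau_{ij}u_j$ for $3\leq i\leq d$.

By Theorem~\ref{t:main} and interior estimates, the sums of $|u_j(x)|^2$ and of $\tau_{ij}^2|u_j(x)|^2$ over $\lambda\leq\sigma_j\leq2\lambda$ are, respectively, at least $c\lambda^{1-2\gamma}$ and at most $C\lambda^{1-2\gamma}$. So, for a fixed large $T$, the indices with $\max_i|\tau_{ij}|\leq T$ carry half of the first sum. It suffices to show that there are $O(\lambda)$ of them.

For these indices, each one-dimensional factor is one of the first $O(1)$ Robin eigenfunctions of the interval, by interlacing with the Dirichlet spectrum. The factor on $\Omega'$ has Robin eigenvalue at most $dT$. On a subspace of $H^1(\Omega')$ of finite codimension we have $dT\|v\|^2_{L^2}\leq\frac12\|\nabla v\|^2_{L^2}$. So by the min-max principle and (F2), this factor is one of the first $O(\lambda)$ Robin eigenfunctions of $\Omega'$. For each choice of the positions of the factors in their spectra, the sum of the eigenvalues is strictly decreasing in $\sigma$, and so vanishes at most once.
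\end{proof}

\appendix

\section{Tangent cones of polyhedra}\label{s:geometry}

This appendix contains the three geometric lemmas used above. We rely on Coxeter's theorem (\cite{Cox}, \cite[Chapter 6]{Dav}): a convex polyhedral cone is a chamber if and only if all of its dihedral angles lie in $\EE$. Tangent cones of chambers are chambers, so $\Sigma$ is closed.

\begin{lemma}\label{l:basic}
If $\Omega$ is convex, then $\Sigma$ is the union of the closed edges whose angles are not in $\EE$. If moreover $\Sigma\neq\emptyset$, then $\gamma=\pi/\alpha_*\in(1,\infty)\setminus\mathbb Z$ and $\kappa=0$. If $\Omega$ is not convex, then $\Sigma\neq\emptyset$ and $\frac12<\gamma<1$.
\end{lemma}

\begin{proof}
In the convex case the description of $\Sigma$ is Coxeter's theorem. If $p$ lies on an edge of angle $\alpha\notin\EE$, then $\cone_p$ lies in a wedge of that angle. By domain monotonicity of the first Dirichlet eigenvalue on the sphere, $\mu(p)\geq\pi/\alpha\geq\pi/\alpha_*$. Thus $\gamma(p)\geq\pi/\alpha_*+\frac12$ if $k(p)\geq3$, and the minimum is attained only inside edges.

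For any polyhedron and any $p\in\Sigma$ we have $\gamma(p)>\frac12$, since either $k(p)\geq3$ or $\gamma(p)=\pi/\alpha$ with $\alpha<2\pi$. It remains to show that a polyhedron with no dihedral angle larger than $\pi$ is convex. A generic plane misses the set $\{k\geq3\}$, so it cuts such a polyhedron in a locally convex set, whose components are convex. Join two generic points of $\Omega$ by a polygonal path $y_0,\dots,y_n$ in $\Omega$ for which the planes through $y_0,y_i,y_{i+1}$ are generic. By induction, $[y_0,y_i]\subset\Omega$ for all $i$. Hence $\Omega$ is convex.
\end{proof}

\begin{lemma}\label{l:scales}
There are $c,r_0>0$ such that for all $y\in\pO$ and $r<r_0$ there is a conical ball $B(q,R)\subset B(y,r)$ with $R\geq cr$ and $|y-q|\leq R/4$.
\end{lemma}

\begin{proof}
Let $\pO$ lie in $n$ hyperplanes. By compactness and linear algebra, there is $K\geq1$ such that, for small $t$, those of them which meet $B(y,t)$ have a common point $q$ with $|y-q|\leq Kt$. By the pigeonhole principle, there is $t=r(10K)^{-i}$ with $1\leq i\leq n+1$ such that $B(y,t)$ and $B(y,10Kt)$ meet the same hyperplanes. Put $R:=4Kt$. Every hyperplane meeting $B(q,R)$ passes through $q$, so $\Omega$ is a cone with apex $q$ in this ball. Since the ball contains $y\in\pO$, we have $q\in\pO$.
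\end{proof}

For a tangent cone $\cone=\cone_p$ that is not a chamber, define $\Sigma_\cone$, $\rho_\cone$, $\gamma_\cone$ and $\kappa_\cone$ as for a polyhedron. The tangent cones of $\cone$ are tangent cones of $\Omega$. Hence $\gamma_\cone\geq\gamma$, and $\kappa_\cone\leq\kappa$ if $\gamma_\cone=\gamma$.

\begin{lemma}\label{l:mass}
For $0<\e\leq\frac12$,
$$
\int_{\cone\cap B(0,1)\cap\{\rho_\cone<\e\}}h_p^2\,dy\asymp\e^{2+2\gamma_\cone}|\log\e|^{\kappa_\cone}.
$$
\end{lemma}

\begin{proof}
We use induction on $k=k(p)$. By homogeneity, the unit ball may be replaced by any bounded neighborhood of $0$, at the cost of changing constants. The functions $h_p$ and $\rho_\cone$ do not depend on the variables in $\R^{d-k}$, so we may assume that $d=k$. The region $|y|<2\e$ contributes an amount comparable to $\e^{2\mu(p)+k}=\e^{2+2\gamma(p)}$. If $\Sigma_\cone=\{0\}$, as is the case for $k=2$, there is nothing more to prove.

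Otherwise, let $\gamma'$ and $\kappa'$ be defined using only the points of $\Sigma_\cone\setminus\{0\}$. Cover the part of $\Sigma_\cone$ in the shell $\{1\leq|y|\leq2\}$ by the concentric halves of finitely many conical balls. In the half-ball centered at $q$ we have $h_p\asymp h_q(\cdot-q)$ by (F1), and $k(q)<k$. By the inductive hypothesis, the integral over the shell is comparable to $\e^{2+2\gamma'}|\log\e|^{\kappa'}$. By scaling, the shell $\{t\leq|y|\leq2t\}$ with $t\geq2\e$ contributes an amount comparable to
$$
t^{2\gamma(p)-2\gamma'}\e^{2+2\gamma'}\log^{\kappa'}(t/\e).
$$
Sum over dyadic $t\in[2\e,1]$ and add the central region. The total is comparable to $\e^{2+2\gamma'}|\log\e|^{\kappa'}$ if $\gamma(p)>\gamma'$, to $\e^{2+2\gamma'}|\log\e|^{\kappa'+1}$ if $\gamma(p)=\gamma'$, and to $\e^{2+2\gamma(p)}$ if $\gamma(p)<\gamma'$. In each case the exponents are $\gamma_\cone$ and $\kappa_\cone$.
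\end{proof}

\begin{thebibliography}{GMW26}

\bibitem[BG20]{BG} O.~P. Bruno and J.~Galkowski. Domains without dense Steklov nodal sets. \emph{J. Fourier Anal. Appl.}, 26, 2020. arXiv:1908.03307.

\bibitem[Cox34]{Cox} H.~S.~M. Coxeter. Discrete groups generated by reflections. \emph{Ann. of Math.}, 35:588--621, 1934.

\bibitem[Dah77]{Dah} B.~E.~J. Dahlberg. Estimates of harmonic measure. \emph{Arch. Rational Mech. Anal.}, 65:275--288, 1977.

\bibitem[Dav08]{Dav} M.~W. Davis. \emph{The geometry and topology of Coxeter groups}. Princeton University Press, 2008.

\bibitem[Dec21]{Dec} S.~Decio. Nodal sets of Steklov eigenfunctions near the boundary: inner radius estimates. arXiv:2102.05549, 2021.

\bibitem[EOS06]{EOS} E.~Emsiz, E.~M. Opdam, and J.~V. Stokman. Periodic integrable systems with delta-potentials. \emph{Comm. Math. Phys.}, 264:191--225, 2006.

\bibitem[Gau71]{Gau} M.~Gaudin. Boundary energy of a Bose gas in one dimension. \emph{Phys. Rev. A}, 4:386--394, 1971.

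\bibitem[GLPS19]{GLPS} A.~Girouard, J.~Lagac\'e, I.~Polterovich, and A.~Savo. The Steklov spectrum of cuboids. \emph{Mathematika}, 65:272--310, 2019.

\bibitem[GMW26]{GMW} J.~Galkowski, M.~Malagutti, and R.~P.~T. Wang. Scattering for the Dirichlet-to-Neumann map and the Steklov spectrum. arXiv:2610.34588, 2026.

\bibitem[GP17]{GP} A.~Girouard and I.~Polterovich. Spectral geometry of the Steklov problem. \emph{J. Spectr. Theory}, 7:321--359, 2017.

\bibitem[GT19]{GT} J.~Galkowski and J.~A. Toth. Pointwise bounds for Steklov eigenfunctions. \emph{J. Geom. Anal.}, 29:142--193, 2019.

\bibitem[Gut82]{Gut} E.~Gutkin. Integrable systems with delta-potential. \emph{Duke Math. J.}, 49:1--21, 1982.

\bibitem[GW26]{GW} J.~Galkowski and R.~P.~T. Wang. Lower bounds on Steklov eigenfunctions for a class of curvilinear polygons. arXiv:2610.31387, 2026.

\bibitem[HL01]{HL} P.~D. Hislop and C.~V. Lutzer. Spectral asymptotics of the Dirichlet-to-Neumann map on multiply connected domains in $\R^d$. \emph{Inverse Problems}, 17:1717--1741, 2001.

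\bibitem[Hof52]{Hof} A.~J. Hoffman. On approximate solutions of systems of linear inequalities. \emph{J. Research Nat. Bur. Standards}, 49:263--265, 1952.

\bibitem[JK82]{JK} D.~S. Jerison and C.~E. Kenig. Boundary behavior of harmonic functions in non-tangentially accessible domains. \emph{Adv. Math.}, 46:80--147, 1982.

\bibitem[KLS14]{KLS} C.~E. Kenig, F.~Lin, and Z.~Shen. Periodic homogenization of Green and Neumann functions. \emph{Comm. Pure Appl. Math.}, 67:1219--1262, 2014.

\bibitem[LPPS22]{LPPS} M.~Levitin, L.~Parnovski, I.~Polterovich, and D.~A. Sher. Sloshing, Steklov and corners: asymptotics of Steklov eigenvalues for curvilinear polygons. \emph{Proc. Lond. Math. Soc.}, 125:359--487, 2022.

\bibitem[Mou81]{Mou} E.~Mourre. Absence of singular continuous spectrum for certain self-adjoint operators. \emph{Comm. Math. Phys.}, 78:391--408, 1981.

\bibitem[Par26]{Park} J.~Park. Edge spectral invariants and second-order Steklov asymptotics for the regular tetrahedron. arXiv:2611.02733, 2026.

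\bibitem[PST19]{PST} I.~Polterovich, D.~A. Sher, and J.~A. Toth. Nodal length of Steklov eigenfunctions on real-analytic Riemannian surfaces. \emph{J. Reine Angew. Math.}, 754:17--47, 2019.

\bibitem[She13]{Shen} Z.~Shen. Commutator estimates for the Dirichlet-to-Neumann map in Lipschitz domains. arXiv:1308.6226, 2013.

\end{thebibliography}
\end{document}
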